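\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\eps}{\varepsilon}

\title{Induced subgraphs of Ramsey graphs with prescribed order and size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph on $n$ vertices is \emph{$C$-Ramsey} if all its cliques and independent sets have fewer than $C\log n$ vertices. Confirming a conjecture of Erd\H os, Faudree and S\'os, Kwan and Sudakov showed that the induced subgraphs of such a graph realise $\Omega(n^{5/2})$ pairs (number of vertices, number of edges). We determine this set of pairs asymptotically. For every $\ell$, the $\ell$-vertex induced subgraphs realise every number of edges between the smallest and the largest, except possibly within $O(\ell^{5/3}/\log^{1/3}\ell)$ of the two extremes. This error term is best possible for $\ell\ge n^{\Omega(1)}$ with $n-\ell\ge n^{2/3}$. We deduce an optimal lower bound on the number of different edge counts for every $\ell$. We also deduce that every integer from $0$ to $e(G)-O(n^{5/3}/\log^{1/3}n)$ is the number of edges of an induced subgraph, which is again optimal. This sharpens the theorem with which Kwan, Sah, Sauermann and Sawhney settled the Erd\H os--McKay conjecture, and gives an elementary proof of that conjecture.
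\end{abstract}

\section{Introduction}

Call a set of vertices \emph{homogeneous} if it is a clique or an independent set, and call an $n$-vertex graph \emph{$C$-Ramsey} if all its homogeneous sets have fewer than $C\log_2 n$ vertices. By theorems of Erd\H os and Szekeres~\cite{ES35} and Erd\H os~\cite{Erd47}, these are the graphs whose homogeneous sets are as small as possible, up to a constant factor. The standard examples are random, and a long series of papers shows that many features of random graphs follow from the Ramsey property alone. For instance, Ramsey graphs are neither sparse nor nearly complete (Erd\H os and Szemer\'edi~\cite{ES72}), they contain all graphs on $c\log n$ vertices as induced subgraphs for some $c=c(C)>0$ (Pr\"omel and R\"odl~\cite{PR}), they have exponentially many non-isomorphic induced subgraphs (Shelah~\cite{She}), and they have induced subgraphs with many distinct degrees~\cite{BS,JKLY}.

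Two of the best known problems in this area, both recorded in~\cite{Erd92}, concern the sets
\[
\Phi(G)=\{e(U):U\subseteq V(G)\},\qquad \Psi(G)=\{(|U|,e(U)):U\subseteq V(G)\},
\]
where $e(U)$ is the number of edges inside $U$. Erd\H os, Faudree and S\'os conjectured that $|\Psi(G)|=\Omega(n^{5/2})$ for every $C$-Ramsey graph $G$. After progress in~\cite{AK,ABKS}, this was proved by Kwan and Sudakov~\cite{KS19}. Erd\H os and McKay conjectured that $\Phi(G)$ contains all integers from $0$ to $\Omega(n^2)$. After progress in~\cite{CFM,AKS,NST,KS20,LP}, this was proved by Kwan, Sah, Sauermann and Sawhney~\cite{KSSS}, who obtained all integers up to $(1-o(1))e(G)$.

Neither result says which pairs belong to $\Psi(G)$. Write
\[
\Psi(\ell,G)=\{e(U):|U|=\ell\}.
\]
The proof in~\cite{KS19} shows that $|\Psi(\ell,G)|=\Omega(n^{3/2})$ for $\Omega(n)$ unspecified values of $\ell$. The proof in~\cite{KSSS} estimates the point probabilities of $e(U)$ for a binomial random set $U$, and as explained there, the corresponding lower bound is false for random sets of a fixed size. As far as we know, long intervals in $\Psi(\ell,G)$, for $\ell$ linear in $n$, have previously been found only in random graphs (see~\cite[Section~4]{AK} and~\cite{BPST}).

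Let $m_\ell$ and $M_\ell$ be the smallest and largest elements of $\Psi(\ell,G)$, and let $D_\ell=M_\ell-m_\ell$. In this paper we show that in a Ramsey graph the trivial necessary condition $m_\ell\le x\le M_\ell$ is almost sufficient for $x\in\Psi(\ell,G)$.

\begin{thm}\label{thm:main}
For every $C>0$ there is $K>0$ with the following property. Let $G$ be an $n$-vertex $C$-Ramsey graph, let $2\le \ell<n$, and put
\[
k=\min\{\ell,n-\ell\},\qquad \eta=\frac{K\ell^{2/3}}{k\log^{1/3}\ell}.
\]
Then for every integer $x$ with $m_\ell+\eta D_\ell\le x\le M_\ell-\eta D_\ell$, there is an induced subgraph of $G$ with exactly $\ell$ vertices and exactly $x$ edges.
\end{thm}

Any $\ell$-set can be turned into any other by at most $k$ exchanges of vertices, so $D_\ell\le k\ell$. Hence every missing value lies within $K\ell^{5/3}/\log^{1/3}\ell$ of $m_\ell$ or $M_\ell$. Also, $\Psi(\ell,G)$ contains an interval of length $(1-o(1))D_\ell$ whenever $\ell\to\infty$ and $n-\ell=\omega(n^{2/3}/\log^{1/3}n)$.

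From Theorem~\ref{thm:main} and a weighted version of it, we obtain a form of the Kwan--Sudakov theorem for each individual order, and an asymptotic formula for $|\Psi(G)|$.

\begin{thm}\label{thm:count}
Fix $C>0$ and let $G$ be an $n$-vertex $C$-Ramsey graph. For every $1\le\ell<n$, with $k=\min\{\ell,n-\ell\}$, we have
\begin{equation}\label{eq:count}
|\Psi(\ell,G)|=\Omega\Big(k^{3/2}\sqrt{\min\{k,\log(n/k)\}}\Big).
\end{equation}
Moreover, $|\Psi(G)|=(1+o(1))\sum_\ell D_\ell$.
\end{thm}

We also obtain the optimal error term in the theorem of Kwan, Sah, Sauermann and Sawhney.

\begin{thm}\label{thm:EM}
For every $C>0$ there is $K>0$ such that if $G$ is a $C$-Ramsey graph on $n\ge2$ vertices, then $\Phi(G)$ contains every integer $x$ with $0\le x\le e(G)-Kn^{5/3}/\log^{1/3}n$.
\end{thm}

Up to constant factors, \eqref{eq:count} and Theorem~\ref{thm:EM} are best possible, and so is Theorem~\ref{thm:main} for $\ell\ge n^{\Omega(1)}$. To see where the exponent $5/3$ comes from, delete $j$ vertices from a random-like regular graph. The number of remaining edges is determined by $j$ up to $O(j^{3/2}\sqrt{\log n})$, while increasing $j$ by one shifts it by $\Theta(n)$. So there are gaps until $j$ has order $n^{2/3}/\log^{1/3}n$. The details are in Section~\ref{sec:sharp}.

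Our proofs are combinatorial and do not use the main results of~\cite{KS19} or~\cite{KSSS}. Section~\ref{sec:discussion} describes the strategy and its relation to earlier work, and Section~\ref{sec:tools} contains the tools. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main}, and Theorems~\ref{thm:count} and~\ref{thm:EM} in Section~\ref{sec:deductions}. Section~\ref{sec:concluding} lists some remaining questions.

\subsection{Notation and basic definitions}

Logarithms are to base $2$. Implied constants may depend on $C$ and on other quantities declared to be fixed, and $f=\Omega(g)$ means $f\ge cg$ for a constant $c>0$. In all lemmas the number of vertices is assumed to be sufficiently large in terms of the fixed quantities. We often use that in an $n$-vertex $C$-Ramsey graph, any set of at least $n^\alpha$ vertices induces a $(C/\alpha)$-Ramsey graph.

We write $d_U(v)$ for the number of neighbours of $v$ in $U$, and $e(A,B)$ for the number of edges between disjoint sets $A$ and $B$. For a function $\phi$ and a set $X$, let $\phi(X)=\sum_{v\in X}\phi(v)$. For a weight function $w$ on the vertices, let
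\[
e_w(X)=e(X)+w(X).
\]

A \emph{switch} of size $\kappa$ is an ordered pair $\sigma=(\bx,\by)$ of $\kappa$-sets of vertices, which need not be disjoint. Its vertex set is $\bx\cup\by$. To \emph{perform} $\sigma$ is to pass from $U\cup\bx$ to $U\cup\by$, where $U$ is disjoint from $\bx\cup\by$. To \emph{reverse} $\sigma$ is to replace it by $(\by,\bx)$. An \emph{exchange} is a switch of size $1$. We write
\[
\phi(\sigma)=\phi(\by)-\phi(\bx),\qquad d_\sigma(v)=d_{\by}(v)-d_{\bx}(v).
\]
Thus $d_U(\sigma)=d_\sigma(U)$ for every set $U$, and performing $\sigma$ changes $e_w$ by
\begin{equation}\label{eq:switch}
e_w(U\cup\by)-e_w(U\cup\bx)=w(\sigma)+d_U(\sigma)+e(\by)-e(\bx).
\end{equation}

\section{Discussion and main ideas of the proof}\label{sec:discussion}

As in~\cite{AK,ABKS,KS19}, we start by walking from a sparsest $\ell$-set to a densest one, one exchange at a time. This brings us within $O(n)$ of any target $x$. To remove the error we set aside some vertices in advance, and build from them three devices which work at finer and finer scales.

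The first consists of four sets $A^-,A^+,B^-,B^+$ of size $J$ such that
\[
e(A^+,B^+)-e(A^+,B^-)-e(A^-,B^+)+e(A^-,B^-)=\Omega\big(J^{3/2}\sqrt{\log n}\big).
\]
Whatever the rest of our set is, moving between $A^-$ and $A^+$ and between $B^-$ and $B^+$ sweeps out a range of this length. The range exceeds one step of the walk when $J$ is a large multiple of $n^{2/3}/\log^{1/3}n$, and this determines the error term in Theorem~\ref{thm:main}. If the vertices involved have similar degrees, the error drops to $O(n^{0.85})$.

The second device is a bounded number of families of switches, each of which reduces the error by a small power of $n$. It leaves an error of $n^\beta$, with $\beta>0$ as small as we like. Here we use an idea of Kwan and Sudakov~\cite{KS19}: although single vertices may have very different degrees, there are many sets of bounded size with exactly equal degree sums and quite different neighbourhoods.

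The third device consists of $\Theta(\log n)$ exchanges which do not interact and are worth exactly $1,2,4,\dots$ edges. Each of their vertices has many private neighbours, which we use to set these values. This is in the spirit of Alon, Krivelevich and Sudakov~\cite{AKS}; private neighbourhoods also appear in the work of Long and Ploscaru~\cite{LP}.

The main difficulty is that coarse moves disturb the fine devices. If we walked in a random order, as in~\cite{KS19}, the value of a switch would typically fluctuate by about $\sqrt n$, which would ruin all smaller scales. Instead we list the switches from the finest to the coarsest, and use a vector balancing argument to choose an order in which the value of the $a$th switch fluctuates by only $O(a\log n)$. There are few switches at the fine scales, so every device keeps working throughout all the coarser moves.

Finally, installing the devices alters $O(J)$ vertices of the two extremal sets. We can do this in $\Omega(k/J)$ disjoint ways, and since $e(U)$ is a quadratic polynomial, one of these ways costs only $O(JD_\ell/k)$ edges.

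\section{Basic tools}\label{sec:tools}

\subsection{Tools from extremal graph theory}

We begin with the theorem of Erd\H os and Szemer\'edi~\cite{ES72}.

\begin{thm}\label{thm:ES}
For every $C$ there is $\eps>0$ such that every sufficiently large $C$-Ramsey graph has edge density between $\eps$ and $1-\eps$.
\end{thm}

To handle small $\ell$ we need Ramsey subgraphs of every order. We use the following bound of Kleitman and Winston~\cite{KW}, in the form given in~\cite{Sam}. Suppose that in an $n$-vertex graph every set of at least $R$ vertices has density at least $\eps$, and that the integer $q$ satisfies $R\ge e^{-\eps q}n$. Then for each $t\ge q$ there are at most $\binom nq\binom R{t-q}$ independent sets of size $t$.

\begin{lem}\label{lem:sample}
For every $C$ there is $C'$ such that for all sufficiently large $N$, every $C$-Ramsey graph on $n\ge N$ vertices has a $C'$-Ramsey induced subgraph on $N$ vertices.
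\end{lem}

\begin{proof}
If $N\ge n^{1/4}$ then any $N$ vertices will do. Otherwise let $R=\lceil n/N^2\rceil\ge\sqrt n$. By Theorem~\ref{thm:ES} there is $\eps=\eps(C)>0$ such that all sets of at least $R$ vertices have density in $[\eps,1-\eps]$. Let $q=\lceil 2\eps^{-1}\ln N\rceil$ and apply the above bound to the graph and its complement. The expected number of homogeneous $3q$-sets in a random $N$-set is at most
\[
2n^q(2n/N^2)^{2q}(N/n)^{3q}=2(4/N)^q<1.\qedhere
\]
\end{proof}

\subsection{Neighbourhoods in Ramsey graphs}

Say that a vertex $v$ is \emph{$\rho$-exceptional} for a set $W$ if $d_W(v)<\rho|W|$ or $d_W(v)>(1-\rho)|W|$. The next statement is a version of the richness lemma of Kwan and Sudakov~\cite{KS20}, which builds on~\cite{BS}; a version with polynomial parameters is used in~\cite{KSSS}. We include the short proof.

\begin{lem}\label{lem:rich}
Fix $C$ and let $\gamma=0.001$. There is $0<\rho\le\gamma$ such that every $n$-vertex $C$-Ramsey graph has a set $U$ of at least $n^{1-\gamma}$ vertices with the following property. For each $W\subseteq U$ with $|W|\ge n^{-\rho}|U|$, at most $n^\gamma$ vertices of $U$ are $\rho$-exceptional for $W$.
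\end{lem}

\begin{proof}
Let $t=\lceil n^\gamma/2\rceil$. By Theorem~\ref{thm:ES}, all sets of at least $t$ vertices have density in $[\eps,1-\eps]$, for some $\eps=\eps(C)>0$. Let $s=\lceil4/\eps\rceil$ and $\rho=\gamma/(4s)$, and suppose there is no suitable $U$.

Starting with the whole vertex set $U_0$, we construct sets $U_0\supseteq U_1\supseteq\dots\supseteq U_{2s}$ with $|U_i|\ge(n^{-\rho}/4)^in\ge n^{1-\gamma}$, and $t$-sets $S_i\subseteq U_{i-1}\setminus U_i$. Given $U_{i-1}$, take a set $W\subseteq U_{i-1}$ for which the property fails, and let $S_i\subseteq U_{i-1}$ consist of $t$ vertices which are exceptional for $W$ in the same direction. By Markov's inequality, either at least half of the vertices $v\in W$ have $d_{S_i}(v)\le2\rho t$, or at least half have $d_{S_i}(v)\ge(1-2\rho)t$. Let $U_i$ consist of those vertices in this half that are not in $S_i$. Then $|U_i|\ge|W|/4$, as required.

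One of the two alternatives occurs $s$ times. The union of the corresponding $s$ sets $S_i$ has density at most $1/s+2\rho<\eps$ in the graph or in its complement, a contradiction.
\end{proof}

The following consequence provides our finest device.

\begin{lem}\label{lem:private}
Fix $C$. There is $\beta_0>0$ such that the following holds. Suppose the vertices of an $n$-vertex $C$-Ramsey graph are partitioned into at most $n^{0.9}$ classes, and let $p\le\beta_0\log n$. Then there is a set $\Lambda=\{v_1,v_1',\dots,v_p,v_p'\}$ of $2p$ vertices such that:
\begin{enumerate}
\item for each $t$, the vertices $v_t$ and $v_t'$ lie in the same class;
\item there are no edges between $\{v_s,v_s'\}$ and $\{v_t,v_t'\}$ for $s\ne t$;
\item at least $n^{0.99}$ vertices outside $\Lambda$ have no neighbour in $\Lambda$;
\item each $v\in\Lambda$ has at least $n^{0.99}$ \emph{private neighbours}, meaning vertices outside $\Lambda$ whose only neighbour in $\Lambda$ is $v$.
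\end{enumerate}
\end{lem}

\begin{proof}
Take $U$ and $\rho$ from Lemma~\ref{lem:rich}, and choose $\beta_0$ small enough that $(\rho/2)^{2p}\ge n^{-\rho}$. We build $\Lambda\subseteq U$ one vertex at a time. At each stage, the \emph{null cell} is the set of vertices of $U\setminus\Lambda$ with no neighbour in $\Lambda$, and the other \emph{cells} are the sets of private neighbours in $U$ of the vertices of $\Lambda$. We maintain that every cell has size at least
\[
(\rho/2)^{|\Lambda|}|U|\ge n^{-\rho}|U|\ge n^{0.998}.
\]
This is preserved if the next vertex is not $\rho$-exceptional for any current cell, a requirement which excludes $O(n^{0.001}\log n)$ vertices of $U$. When we come to choose a new pair, some class has at least $n^{0.098}$ vertices in the null cell. We choose first $v_t$ and then $v_t'$ from among these vertices.
\end{proof}

\subsection{Probabilistic tools}

Let $S=\sum_{i=1}^s\pm a_i$, where the $a_i$ are nonzero integers and the signs are independent and uniform. Then $S$ is symmetric, $\E S^2\ge s$ and $\E S^4\le3(\E S^2)^2$. So the Paley--Zygmund inequality, applied to $S^2$, gives
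\begin{equation}\label{eq:PZ}
\Pr\big(S\ge\sqrt s/2\big)\ge\frac3{32}>\frac1{11}.
\end{equation}
We use this to prove a discrepancy lemma, by a random sign argument of the kind used in~\cite{ESp,EGPS}. We need a version which is insensitive to vertex weights.

\begin{lem}\label{lem:disc}
Fix $C$. There is $0<c\le1/4$ such that for $1\le j\le cn$, every $n$-vertex $C$-Ramsey graph has disjoint $j$-sets $A^-,A^+,B^-,B^+$ with
\[
\Delta:=e(A^+,B^+)-e(A^+,B^-)-e(A^-,B^+)+e(A^-,B^-)=\Omega\Big(j^{3/2}\sqrt{\min\{j,\log(n/j)\}}\Big).
\]
For any weight function $w$ and any set $U$ disjoint from these four sets, two of the four numbers $e_w(U\cup A\cup B)$, with $A\in\{A^-,A^+\}$ and $B\in\{B^-,B^+\}$, differ by at least $\Delta/2$.
\end{lem}

\begin{proof}
The last sentence holds because the alternating sum of the four numbers is $\Delta$.

Let $\chi$ be the indicator function of the edge set. Call a quadruple $(a,a',b,b')$ of distinct vertices \emph{good} if $\chi(ab)+\chi(a'b')\ne\chi(ab')+\chi(a'b)$. Consider eight distinct vertices such that $u_1u_2,u_3u_4$ are edges and $v_1v_2,v_3v_4$ are non-edges. If they contained no good quadruple, then the $u_i$ would form a clique and the $v_i$ an independent set. It would follow that $\chi(u_iv_i)+\chi(u_{i'}v_{i'})=1$ for all distinct $i,i'\in\{1,2,3\}$, which is impossible. By Theorem~\ref{thm:ES} there are $\Omega(n^8)$ such $8$-tuples, so there are $\Omega(n^4)$ good quadruples.

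Choose $\lfloor n/4\rfloor+j$ disjoint ordered pairs of distinct vertices at random, and view them as exchanges. Form a matrix whose rows are the first $\lfloor n/4\rfloor$ exchanges $\sigma$, whose columns are the other $j$ exchanges $\tau$, and whose entries are $d_\tau(\sigma)$. Each entry is nonzero with probability $\Omega(1)$. So for some $\delta=\delta(C)\in(0,1)$ we can fix a choice in which at least $\delta n$ rows have at least $\delta j$ nonzero entries.

Put $c=\delta/11$, and let $s$ be the largest integer with $s\le\lceil\delta j\rceil$ and $11^{-s}\delta n\ge j$. Then $s\ge1$ and $s=\Omega(\min\{j,\log(n/j)\})$. Reverse each column exchange independently with probability $1/2$. In each of the rows found above, split the nonzero entries into $s$ blocks of size $\Omega(j/s)$ and apply \eqref{eq:PZ} to each block. With probability at least $11^{-s}$, the row sum is $\Omega(\sqrt{js})$. Hence in some outcome there are $j$ rows with sum $\Omega(\sqrt{js})$. Let $A^-$ and $A^+$ consist of the first and the second vertices of these $j$ exchanges, and define $B^-$ and $B^+$ from the columns in the same way. Then $\Delta$ is the total of these $j$ row sums.
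\end{proof}

In particular, suppose that $k=\min\{\ell,n-\ell\}$ is large, and take $j=\lfloor ck\rfloor$ and $|U|=\ell-2j$. We find that in an $n$-vertex $C$-Ramsey graph, for every $w$,
\begin{equation}\label{eq:range}
\max_{|X|=\ell}e_w(X)-\min_{|X|=\ell}e_w(X)=\Omega\Big(k^{3/2}\sqrt{\min\{k,\log(n/k)\}}\Big).
\end{equation}

\subsection{Switching analysis}

The next lemma is a relative of the Steinitz rearrangement lemma. The error for each function depends on its position in the list, and not on the length of the list. Bounds of this type go back to Beck and Spencer~\cite{BeS}, and the proof uses the rounding method of Beck and Fiala~\cite{BF}.

\begin{lem}\label{lem:order}
Suppose $X^+$ is obtained from $X^-$ by performing $m\ge1$ vertex-disjoint switches of size $O(1)$. Let $\phi_1,\phi_2,\dots$ be a finite list of real functions on the vertices, with all values $O(1)$. Then the switches can be performed in such an order that the successive sets $X^-=X_0,X_1,\dots,X_m=X^+$ satisfy
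\[
\phi_a(X_t)=\Big(1-\frac tm\Big)\phi_a(X^-)+\frac tm\,\phi_a(X^+)+O\big(a\log(2m)\big)\qquad\text{for all $a$ and $t$.}
\]
\end{lem}

\begin{proof}
Let $E$ be the set of switches. For $a\ge 1$, define $f_a$ on $E$ by subtracting from $\sigma\mapsto\phi_a(\sigma)$ its mean. Then $f_a(E)=0$, and after rescaling we may assume $|f_a|\le1$. Let $f_0$ be the constant function $1$. We need an ordering of $E$ in which the sum of $f_a$ over any initial segment is $O(a\log(2m))$, for all $a\ge1$.

We first show that every $I\subseteq E$ has a subset $I'$ with
\begin{equation}\label{eq:halve}
|f_a(I')-f_a(I)/2|<a+1\qquad\text{for all }a\ge0.
\end{equation}
Start with the point $z\in[0,1]^I$ whose coordinates all equal $1/2$. Suppose that $z$ currently has $s\ge1$ non-integer coordinates. Changing only these, we can move $z$ along a line on which the sums $\sum_\sigma z_\sigma f_a(\sigma)$ with $0\le a\le s-2$ are constant, until another coordinate becomes $0$ or $1$. Repeat this until $z$ is the indicator vector of a set $I'$. The sum with index $a$ does not change until at most $a+1$ non-integer coordinates remain, and each of these then changes by less than $1$ in total. This proves \eqref{eq:halve}.

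The set $I\setminus I'$ also satisfies \eqref{eq:halve}, and the case $a=0$ shows that the two parts have sizes $\lfloor|I|/2\rfloor$ and $\lceil|I|/2\rceil$. Split $E$ in this way repeatedly, to get a binary tree of sets which has depth $\lceil\log m\rceil$ and whose leaves are singletons. By induction from the root, every set $I$ in the tree has $|f_a(I)|\le2(a+1)$ for all $a\ge1$. Order $E$ by reading the leaves from left to right. Every initial segment is a disjoint union of at most $\lceil\log m\rceil+1$ sets of the tree, which gives the result.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We prove a slightly more general statement, which allows vertex weights and requires only part of the graph to be Ramsey.

\begin{lem}\label{lem:weighted}
Fix $C$. There is $K$ such that the following holds. Let $G$ be a graph on a set $V$ of at most $2N$ vertices which has an $N$-vertex $C$-Ramsey induced subgraph, and let $w:V\to\ZZ$ satisfy $|w(v)|\le N$ for all $v$. Let $0<\ell<|V|$, and put
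\[
k=\min\{\ell,|V|-\ell\},\qquad\eta=\frac{KN^{2/3}}{k\log^{1/3}N}.
\]
Let $m$ and $M$ be the minimum and maximum of $e_w$ over $\ell$-sets, and let $D=M-m$. Then every integer $x$ with $m+\eta D\le x\le M-\eta D$ equals $e_w(X)$ for some $\ell$-set $X$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main} given Lemma~\ref{lem:weighted}]
The theorem is trivial when $\eta>1$, so by increasing $K$ we may assume that $\ell$ is large. If $\ell\ge n/2$, apply the lemma with $N=n$ and $w=0$. Otherwise let $N=2\ell$, and use Lemma~\ref{lem:sample} to find $N$ vertices inducing a $C'$-Ramsey graph. Add to these the vertices of a sparsest and of a densest $\ell$-set. The resulting induced subgraph has between $N$ and $2N$ vertices, and has the same values of $k$, $m_\ell$ and $M_\ell$ as $G$. Apply the lemma to it with $w=0$.
\end{proof}

The main step towards Lemma~\ref{lem:weighted} is that any two $\ell$-sets can be slightly perturbed so that all values between them are attained.

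\begin{lem}\label{lem:key}
Fix $C$. There is $K_0$ such that the following holds, with $G,w,N,\ell,k$ as in Lemma~\ref{lem:weighted} and $J=\lceil K_0N^{2/3}/\log^{1/3}N\rceil$. Suppose $k\ge100J$. Let $S^-$ and $S^+$ be $\ell$-sets, and let $F$ be a set of at most $k/2$ vertices. Then there are $\ell$-sets $T^-$ and $T^+$ such that:
\begin{enumerate}
\item each of $T^-\triangle S^-$ and $T^+\triangle S^+$ has size at most $10J$ and is disjoint from $F$;
\item every integer $x$ with $e_w(T^-)\le x\le e_w(T^+)$ equals $e_w(X)$ for some $\ell$-set $X$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:weighted} given Lemma~\ref{lem:key}]
We may assume $k\ge100J$, since otherwise $\eta>1$ for large $K$. Choose $\ell$-sets with $e_w(S^-)=m$ and $e_w(S^+)=M$. Apply Lemma~\ref{lem:key} to them $s=\lfloor k/(40J)\rfloor$ times, each time taking $F$ to be the union of all previous symmetric differences. Let $T_i^-,T_i^+$, for $1\le i\le s$, be the resulting sets.

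The sets $T_i^+\triangle S^+$ are pairwise disjoint. Starting from $S^+$, make each of these $s$ modifications independently with probability $\theta$. This gives a random $\ell$-set $T$. The function $g(\theta)=\E[M-e_w(T)]$ takes values in $[0,D]$ and vanishes at $0$. It is a polynomial of degree at most $2$, because each edge is affected by at most two modifications. Therefore
\[
\sum_{i=1}^s\big(M-e_w(T_i^+)\big)=g'(0)=4g(1/2)-g(1)\le4D.
\]
In the same way, $\sum_i(e_w(T_i^-)-m)\le4D$. All the summands are nonnegative, so for some $i$ both $M-e_w(T_i^+)$ and $e_w(T_i^-)-m$ are at most $8D/s$. For large $K$ this is at most $\eta D$, and property~2 of Lemma~\ref{lem:key} completes the proof.
\end{proof}

To prove Lemma~\ref{lem:key} we need one more ingredient, namely the second device of Section~\ref{sec:discussion}.

\begin{lem}\label{lem:adjust}
Fix $C,\beta>0$. Consider a $C$-Ramsey graph on a set $R$ of $r$ vertices, an integer $u$ with $r/3\le u\le2r/3$, and functions $\phi_1,\dots,\phi_7:R\to\ZZ$ bounded in absolute value by $r^2$. Then there are a $u$-set $X^0\subseteq R$ and a list $\sigma_1,\sigma_2,\dots$ of at most $r$ switches in $R$, each of size $O(1)$, such that:
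\begin{enumerate}
\item $\phi_j(\sigma_a)=0$ for all $j$ and $a$;
\item if $w:R\to\ZZ$ satisfies $|w(\sigma_a)|\le a\log^5r$ for all $a$, and if $|y|\le r^{1.3}$, then there is a $u$-set $X\subseteq R$ with $|e_w(X)-e_w(X^0)-y|\le r^\beta$.
\end{enumerate}
\end{lem}

It is important that $X^0$ and the switches are chosen before $w$. We prove Lemma~\ref{lem:key} in Section~\ref{sec:key}, and Lemma~\ref{lem:adjust} in Section~\ref{sec:adjust}.

\subsection{Proof of Lemma~\ref{lem:key}}\label{sec:key}

Statements involving $\pm$ are meant for each of the two signs. As $|F|\le k/2\le N/2$, the Ramsey subgraph has a set $P_0$ of at least $N/8$ vertices which avoids $F$ and is either contained in or disjoint from each of $S^-$ and $S^+$. Our devices will occupy a set $Z\subseteq P_0$ of exactly $5J$ vertices, and our $\ell$-sets will use $u_0=2J+\lfloor J/2\rfloor$ of these at the two ends of the walk.

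We first make room for them. If $P_0\cap S^\pm=\emptyset$, obtain $\tilde S^\pm$ from $S^\pm$ by deleting $u_0$ vertices not in $F$. If $P_0\subseteq S^\pm$, obtain $\tilde S^\pm$ by adding $5J-u_0$ vertices not in $F$. This is possible since $k-|F|\ge50J$. In either case no vertex of $P_0$ is affected, and for every $5J$-set $Z\subseteq P_0$ we have
\begin{equation}\label{eq:room}
|\tilde S^\pm\setminus Z|=\ell-u_0,\qquad \tilde S^\pm\cap Z\in\{\emptyset,Z\}.
\end{equation}

\medskip\noindent\emph{Choosing $Z$.}
The two functions $w^\pm=w+d_{\tilde S^\pm}$ take values in $[-N,3N]$. By the pigeonhole principle, there is $P_1\subseteq P_0$ of size $\Omega(N^{0.7})$ on which each of them varies by at most $N^{0.85}$. Partition $P_1$ into $O(N^{0.5})\le|P_1|^{0.9}$ classes, on each of which both functions vary by at most $N^{0.6}$.

The graph $G[P_1]$ is $2C$-Ramsey. So for a small constant $\beta=\beta(C)\in(0,1/2)$, we can apply Lemma~\ref{lem:private} to it with $p=\lfloor\beta\log N\rfloor$. Let $\Lambda=\{v_1,v_1',\dots,v_p,v_p'\}$ be the resulting set, let $I=\{v_1,\dots,v_p\}$, and let $\tau_t$ be the exchange $(\{v_t\},\{v_t'\})$. Let $P_2$ be the set of vertices of $P_1\setminus\Lambda$ with no neighbour in $\Lambda$. Then $|P_2|\ge N^{0.69}$, and each vertex of $\Lambda$ has at least $N^{0.69}$ private neighbours in $P_1$.

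Apply Lemma~\ref{lem:disc} to the $2C$-Ramsey graph $G[P_2]$ with $j=J$. This gives $J$-sets $A^\pm,B^\pm$ with $\Delta=\Omega(J^{3/2}\sqrt{\log N})$, where the implied constant depends only on $C$. We fix $K_0$ large enough that
\begin{equation}\label{eq:Delta}
\Delta\ge8N.
\end{equation}
Let $L\subseteq P_1$ consist of $\lfloor N^{0.65}\rfloor$ private neighbours of each vertex of $\Lambda$, together with $\lfloor N^{0.65}\rfloor$ unused vertices of $P_2$. Finally, choose $R\subseteq P_2$ so that
\[
Z=\Lambda\cup A^-\cup A^+\cup B^-\cup B^+\cup L\cup R
\]
is a disjoint union of size $5J$. Then $r=|R|=(1-o(1))J$.

The purpose of $L$ is to control the values of the $\tau_t$, as follows.
\begin{itemize}
\item[($*$)] Let $y_1,\dots,y_p,q$ be integers with $\sum_t|y_t|\le q\le N^{0.64}$. Then there is a $q$-set $Q\subseteq L$, avoiding any given $2N^{0.64}$ vertices, with $d_Q(\tau_t)=y_t$ for all $t$.
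\end{itemize}
Indeed, take $|y_t|$ private neighbours of $v_t'$ or of $v_t$, according to the sign of $y_t$, and fill up with vertices of $L\cap P_2$.

\medskip\noindent\emph{Choosing $T^-$ and $T^+$.}
The vertices $v_t$ and $v_t'$ have equally many neighbours in $Z$. So by \eqref{eq:room},
\[
|w(\tau_t)+d_{\tilde S^\pm\setminus Z}(\tau_t)|=|w^\pm(\tau_t)|\le N^{0.6}.
\]
Since $2^p\le\sqrt N$, property ($*$) gives sets $Q^\pm\subseteq L$ of size $q_1=\lfloor N^{0.64}\rfloor$ such that the sets $W^\pm=(\tilde S^\pm\setminus Z)\cup Q^\pm$ satisfy
\begin{equation}\label{eq:binary}
w(\tau_t)+d_{W^\pm}(\tau_t)=2^{t-1}\qquad(1\le t\le p).
\end{equation}
Let $Q^0$ be any subset of $L\setminus(Q^-\cup Q^+)$ of size $q_2=\lceil\log^4N\rceil$. Apply Lemma~\ref{lem:adjust} to the $2C$-Ramsey graph $G[R]$, with our constant $\beta$, with
\[
u=u_0-2J-p-q_1-q_2=(1/2+o(1))r,
\]
and with the seven functions $w,d_{W^\pm},d_{A^\pm},d_{B^\pm}$, which are bounded by $2N\le r^2$. We obtain a set $X^0$ and switches $\sigma_a$. Define
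\[
T^\pm=W^\pm\cup A^-\cup B^-\cup Q^0\cup X^0\cup I.
\]
By \eqref{eq:room} these are $\ell$-sets. Also $T^\pm\triangle S^\pm\subseteq Z\cup(\tilde S^\pm\triangle S^\pm)$, so property~1 holds.

\medskip\noindent\emph{Ordering the exchanges.}
Pair up $W^-\setminus W^+$ with $W^+\setminus W^-$ arbitrarily, so that $W^+$ is obtained from $W^-$ by disjoint exchanges. Do the same for $A^-,A^+$ and for $B^-,B^+$. Order each of these three families of exchanges by Lemma~\ref{lem:order}, using the following list of $O(J)$ functions: first the $d_{\tau_t}$, then the $d_{\sigma_a}$ in order, and then the $d_{\{v\}}$ for $v\in Z$. We get sequences $(W_i)$, $(A_j)$ and $(B_{j'})$, leading from $W^-$, $A^-$ and $B^-$ to $W^+$, $A^+$ and $B^+$ respectively. (If $W^-=W^+$, the first sequence has a single term.) Call each set $Y=W_i\cup A_j\cup B_{j'}$ a \emph{state}. All states have the same size.

\begin{claim}\label{claim:state}
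Every state $Y$ has the following properties.
\begin{enumerate}
\item[(i)] $w(\tau_t)+d_Y(\tau_t)=2^{t-1}+O(\log^2N)$ for all $t$.
\item[(ii)] $w(\sigma_a)+d_Y(\sigma_a)=O(a\log^2N)$ for all $a$.
\item[(iii)] If $U\triangle Y\subseteq Z$, then exchanging a vertex of $U\cap Z$ for a vertex of $Z\setminus U$ changes $e_w(U)$ by $O(N^{0.85})$.
\end{enumerate}
\end{claim}

\begin{proof}
The function $d_{\tau_t}$ has position $O(\log N)$ in the list, and it vanishes on $P_2$. So (i) follows from \eqref{eq:binary} and Lemma~\ref{lem:order}. The function $d_{\sigma_a}$ has position $p+a=O(a\log N)$, and its sum over each of $W^\pm,A^\pm,B^\pm$ is zero. As $w(\sigma_a)=0$, this gives (ii).

For (iii), note that $W^\pm\triangle\tilde S^\pm\subseteq Z$ and $U\triangle W_i\subseteq Z$. So by Lemma~\ref{lem:order} there is $\theta\in[0,1]$, depending only on $i$, such that
\[
w(v)+d_U(v)=(1-\theta)w^-(v)+\theta w^+(v)+O(J\log N)\qquad\text{for all }v\in Z.
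\]
The right-hand side varies by $O(N^{0.85})$ on $Z\subseteq P_1$, and (iii) follows from \eqref{eq:switch}.
\end{proof}

\noindent\emph{Reaching the target.}
Let $x$ be an integer with $e_w(T^-)\le x\le e_w(T^+)$.

\begin{claim}\label{claim:coarse}
There is a state $Y$ with $e_w(Y\cup Q^0\cup X^0\cup I)=x+O(N^{0.85})$.
\end{claim}

\begin{proof}
Let $f(i,j,j')=e_w(W_i\cup A_j\cup B_{j'}\cup Q^0\cup X^0\cup I)$. For each $i$, let $H_i$ be the smallest real interval containing all the values $f(i,j,j')$. By \eqref{eq:Delta} and the last part of Lemma~\ref{lem:disc}, each $H_i$ has length at least $4N$. Any exchange changes $e_w$ by at most $4N$, so the endpoints of $H_{i+1}$ are within $4N$ of the corresponding endpoints of $H_i$. Hence $H_i$ and $H_{i+1}$ intersect. The union of the $H_i$ is therefore an interval. It contains $e_w(T^-)$ and $e_w(T^+)$, so $x\in H_i$ for some $i$.

For this $i$, move from a pair $(j,j')$ minimising $f(i,j,j')$ to a pair maximising it, changing one coordinate by one at each step. By Claim~\ref{claim:state}(iii), each step changes $f$ by $O(N^{0.85})$, so at some point $f=x+O(N^{0.85})$.
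\end{proof}

Fix such a state $Y$. The errors in Claim~\ref{claim:state}(i) have absolute values summing to $O(\log^3N)\le q_2$. So by ($*$) there is a $q_2$-set $Q\subseteq L\setminus(Q^-\cup Q^+)$, necessarily disjoint from $Y$, with
\begin{equation}\label{eq:exact}
w(\tau_t)+d_{Y\cup Q}(\tau_t)=2^{t-1}\qquad(1\le t\le p).
\end{equation}
Put $Y'=Y\cup Q\cup I$. Replacing $Q^0$ by $Q$ takes at most $q_2$ exchanges inside $Z$, so by Claim~\ref{claim:state}(iii),
\[
y:=x-2^{p-1}-e_w(Y'\cup X^0)=O(N^{0.85}\log^4N).
\]
In particular $|y|\le N^{0.86}\le r^{1.3}$.

Let $w'=w+d_{Y'}$, so that $e_w(Y'\cup X)=e_w(Y')+e_{w'}(X)$ for all $X\subseteq R$. By Claim~\ref{claim:state}(ii),
\[
|w'(\sigma_a)|=O(a\log^2N+q_2+p)\le a\log^5r.
\]
So property~2 of Lemma~\ref{lem:adjust} gives a $u$-set $X\subseteq R$ for which $e_w(Y'\cup X)$ is within $r^\beta<2^{p-1}$ of $x-2^{p-1}$. Thus $Y'\cup X$ is an $\ell$-set with
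\[
0<x-e_w(Y'\cup X)<2^p.
\]
There are no edges between $X$ and $\Lambda$, or between different pairs $\{v_t,v_t'\}$. So by \eqref{eq:switch} and \eqref{eq:exact}, performing $\tau_t$ increases $e_w$ by exactly $2^{t-1}$, whichever of the other exchanges $\tau_s$ have been performed. Performing those indicated by the binary expansion of $x-e_w(Y'\cup X)$, we obtain an $\ell$-set on which $e_w$ equals $x$. This proves property~2.\qed

\subsection{Proof of Lemma~\ref{lem:adjust}}\label{sec:adjust}

Fix a positive integer $h$ with $0.9^{h-1}<\beta$, let $\kappa=4(3h+8)$, and for $1\le i\le h$ let
\[
b_i=\big\lfloor r^{0.99\cdot0.9^{i-1}}\big\rfloor,\qquad n_i=\lfloor b_i^{0.64}\rfloor.
\]
We will construct $h$ families of switches. The $i$th family will let us move a distance $\Omega(b_i^{1.32})$ in either direction, in steps of size $O(b_i)$.

Let $B_0\subseteq R$ be any set of $u-\sum_{i=1}^h(b_i+\kappa n_i)$ vertices; its only role is to make up the size. Apply Lemma~\ref{lem:rich} to the $2C$-Ramsey graph on $R\setminus B_0$. We obtain a constant $\rho>0$ and a set $U_0\subseteq R\setminus B_0$ with $|U_0|\ge r^{0.998}$, such that for any $W\subseteq U_0$ of size $\Omega(|U_0|)$, at most $r^{0.001}$ vertices of $U_0$ are $\rho$-exceptional for $W$.

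\begin{claim}\label{claim:levels}
For $i=1,\dots,h$ we can find inside $U_{i-1}$ a family $\mathcal S_i$ of $n_i$ switches of size $\kappa$, a set $B_i$ of size $b_i$, and a set $U_i$ of size $\Omega(|U_0|)$, with the switches and the two sets all vertex-disjoint, such that the following hold. Here $X_i^-$ and $X_i^+$ denote the unions of the first and of the second sets of the switches in $\mathcal S_i$.
\begin{enumerate}
\item[(i)] We have $\phi(\sigma)=0$ whenever $\sigma\in\mathcal S_i$ and $\phi$ is one of $\phi_1,\dots,\phi_7,d_{B_0}$, or one of $d_{B_j},d_{X_j^-},d_{X_j^+}$ with $1\le j<i$.
\item[(ii)] We have $\sum_{\sigma\in\mathcal S_i}d_\sigma(v)=\Omega(\sqrt{n_i})$ for every $v\in B_i\cup U_i$.
\end{enumerate}
\end{claim}

\begin{proof}
Since $h$ is a constant, we may lose a constant factor at each stage. Given $U_{i-1}$, we choose the switches one at a time, so that each satisfies (i) and has $d_\sigma(v)\ne0$ for $\Omega(|U_0|)$ vertices $v\in U_{i-1}$.

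To choose the next switch, let $U$ be the set of vertices of $U_{i-1}$ not yet used, so $|U|=\Omega(|U_0|)$. Pick $\kappa$ distinct vertices of $U$ in turn, each not $\rho$-exceptional for the common neighbourhood in $U$ of its predecessors. There are at least $|U|/2$ choices each time. So there are $\Omega(r^{0.998\kappa})$ subsets of $U$ of size $\kappa$ which have at least $\rho^\kappa|U|$ common neighbours in $U$.

Condition (i) involves at most $3h+8=\kappa/4$ functions, each of which takes at most $r^3$ values on $\kappa$-sets. So among the subsets just found there is a collection $\mathcal C$ of size $\Omega(r^{0.248\kappa})$ on which all these functions are constant. Take any $\bx\in\mathcal C$, and let $W$ be its common neighbourhood in $U$. At most $r^{0.001\kappa}$ members of $\mathcal C$ consist entirely of vertices that are $\rho$-exceptional for $W$. Hence some $\by\in\mathcal C$ contains a vertex that is not. At least $\rho|W|$ vertices $v\in W$ are not adjacent to this vertex, and they satisfy $d_{\by}(v)<\kappa=d_{\bx}(v)$. We take $(\bx,\by)$ as the next switch.

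Once all $n_i$ switches are chosen, double counting shows that $\Omega(|U_0|)$ vertices $v\in U_{i-1}$ have $d_\sigma(v)\ne0$ for $\Omega(n_i)$ switches $\sigma\in\mathcal S_i$. Reverse each switch independently with probability $1/2$, which preserves (i). By \eqref{eq:PZ}, there is an outcome in which $\Omega(|U_0|)$ vertices of $U_{i-1}$ satisfy the bound in (ii). Discard those that lie in a switch, let $B_i$ consist of $b_i$ of the others, and let $U_i$ be the rest. Since $b_i+2\kappa n_i=o(|U_0|)$, we have $|U_i|=\Omega(|U_0|)$.
\end{proof}

List all the switches as $\sigma_1,\sigma_2,\dots$, beginning with $\mathcal S_h$, then $\mathcal S_{h-1}$, and so on. The members of $\mathcal S_i$ then have indices $O(n_i)$, and property~1 of the lemma holds by (i). For each $i$, apply Lemma~\ref{lem:order} to $\mathcal S_i$ with the functions $d_{\sigma_1},d_{\sigma_2},\dots$, to get a sequence $X_i^-=X_{i,0},\dots,X_{i,n_i}=X_i^+$. Then
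\begin{equation}\label{eq:interaction}
d_{X_{j,t}}(\sigma)=O(n_i\log r)\qquad\text{for all }\sigma\in\mathcal S_i\text{ and all }j,t.
\end{equation}
For $j<i$ this follows from (i) and Lemma~\ref{lem:order}. For $j\ge i$ it holds because $|X_{j,t}|=O(n_i)$.

Let $B=B_0\cup\dots\cup B_h$. For $\boldsymbol t=(t_1,\dots,t_h)$ with $0\le t_i\le n_i$, define the $u$-set
\[
X(\boldsymbol t)=B\cup X_{1,t_1}\cup\dots\cup X_{h,t_h}.
\]
If $\sigma\in\mathcal S_i$, then by (i) we have $d_B(\sigma)=d_\sigma(B_i\cup\dots\cup B_h)=O(b_i)$. Since $B_{i+1},\dots,B_h\subseteq U_i$, property (ii) gives
\[
\sum_{\sigma\in\mathcal S_i}d_B(\sigma)=\Omega(b_i\sqrt{n_i})=\Omega(b_i^{1.32}).
\]
Choose $t_i^0$ so that the first $t_i^0$ switches of $\mathcal S_i$, in the order in which they are performed, contribute half of this sum, up to an error $O(b_i)$. Put $X^0=X(t_1^0,\dots,t_h^0)$.

It remains to verify property~2, so let $w$ and $y$ be as given there. For any $\boldsymbol t$, increasing $t_i$ by one performs a switch $\sigma\in\mathcal S_i$. By \eqref{eq:switch}, \eqref{eq:interaction} and the assumption on $w$, this changes $e_w(X(\boldsymbol t))$ by
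\[
d_B(\sigma)+O(n_i\log^5r)=O(b_i).
\]
Over all of $\mathcal S_i$, the error terms on the left add up to $O(b_i^{1.28}\log^5r)=o(b_i^{1.32})$. So whatever the other coordinates are, raising $t_i$ from $t_i^0$ to $n_i$ increases $e_w$ by $\Omega(b_i^{1.32})$, and lowering it from $t_i^0$ to $0$ decreases $e_w$ by $\Omega(b_i^{1.32})$. Consequently, if $t_i=t_i^0$ and $e_w(X(\boldsymbol t))$ is at distance $o(b_i^{1.32})$ from the target $e_w(X^0)+y$, then by changing $t_i$ alone we can reduce this distance to $O(b_i)$.

Start from $X^0$ and do this for $i=1,\dots,h$ in turn. This is possible because $|y|\le r^{1.3}=o(b_1^{1.32})$ and $b_i=o(b_{i+1}^{1.32})$ for $i<h$. The final distance is $O(b_h)\le r^\beta$.\qed

\section{Proofs of Theorems~\ref{thm:count} and~\ref{thm:EM}}\label{sec:deductions}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
For \eqref{eq:count} we may assume that $k$ is large, since $|\Psi(\ell,G)|\ge1$. If $\ell\le n/2$ or $k\ge n^{2/3}$, then $\eta\le1/4$ in Theorem~\ref{thm:main}, and \eqref{eq:count} follows from \eqref{eq:range}. So suppose that $\ell=n-k$ with $k<n^{2/3}$. Writing $V=V(G)$ and $d=d_V$, we have
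\begin{equation}\label{eq:complement}
e(V\setminus X)=e(G)-d(X)+e(X)\qquad\text{for all }X\subseteq V.
\end{equation}

Suppose first that $k\ge n^{1/10}$, and let $N=\lceil k^{1.1}\rceil$. By the pigeonhole principle, there is an $N$-set $P$ whose degrees are all within $N$ of some integer $d_0$. The graph $G[P]$ is $10C$-Ramsey. Apply Lemma~\ref{lem:weighted} to its $k$-subsets, with $w(v)=d_0-d(v)$; here $\eta=o(1)$. By \eqref{eq:range}, $e_w$ takes $\Omega(k^{3/2}\sqrt{\log n})$ values on these subsets. By \eqref{eq:complement} these give distinct elements of $\Psi(\ell,G)$.

Now suppose that $k<n^{1/10}$. If there is a set $P$ of at least $\sqrt n$ vertices of equal degree, then $|\Psi(\ell,G)|\ge|\Psi(k,G[P])|$ by \eqref{eq:complement}. As $G[P]$ is $2C$-Ramsey and $\log(|P|/k)=\Omega(\log n)$, we are done by the case treated at the start. Otherwise $G$ has at least $\sqrt n$ distinct degrees. Fix an $(\ell+1)$-set $U$. Since $0\le d(v)-d_U(v)<k$, the graph $G[U]$ has at least $(\sqrt n-k)/k\ge k^2$ distinct degrees. Deleting single vertices from $U$ shows that $|\Psi(\ell,G)|\ge k^2$. This completes the proof of \eqref{eq:count}.

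Finally, $\sum_\ell D_\ell=\Omega(n^{5/2})$ by \eqref{eq:range}, and clearly $|\Psi(G)|\le\sum_\ell(D_\ell+1)$. The orders with $k\le n^{0.7}$ contribute $O(n^{2.4})$ to these sums, because $D_\ell\le kn$. For all other orders Theorem~\ref{thm:main} applies with $\eta=O(n^{-1/30})$. Hence $|\Psi(G)|=(1+o(1))\sum_\ell D_\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EM}]
By increasing $K$ we may assume that $n$ is large. Let $\ell_0$ and $K'$ be large constants, and let $\ell_1=n-\lceil K'n^{2/3}/\log^{1/3}n\rceil$. For $\ell_0\le\ell\le\ell_1$ we have $\eta\le1/4$ in Theorem~\ref{thm:main}, and $D_\ell\ge4\ell$ by \eqref{eq:range}. So $\Phi(G)$ contains every integer within distance $\ell$ of $c_\ell=(m_\ell+M_\ell)/2$.

Both $m_{\ell+1}-m_\ell$ and $M_{\ell+1}-M_\ell$ lie in $[0,\ell]$, so the same is true of $c_{\ell+1}-c_\ell$. Hence $\Phi(G)$ contains every integer between $c_{\ell_0}\le\binom{\ell_0}2$ and $c_{\ell_1}\ge e(G)-n(n-\ell_1)$. It also contains $0,1,\dots,\binom{\ell_0}2$, because by~\cite{PR} every graph on $\ell_0$ vertices is an induced subgraph of $G$.
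\end{proof}

\subsection{Sharpness}\label{sec:sharp}

For even $N$, define a random graph $H_N$ by splitting $N$ vertices into pairs and, independently for every two pairs, inserting one of the two perfect matchings between them uniformly at random. For odd $N$, delete a vertex from $H_{N+1}$. All degrees in $H_N$ are $N/2+O(1)$. For a $j$-set $X$, the number $e(X)$ has mean $j^2/4+O(j)$ and is a sum of at most $j^2$ independent variables with values in $[0,2]$. By Hoeffding's inequality and the union bound, we can fix an outcome in which
\begin{equation}\label{eq:H}
e(X)=j^2/4+O\big(j^{3/2}\sqrt{\log(2N/j)}\big)\qquad\text{for all $j\ge1$ and all $j$-sets $X$.}
\end{equation}
In particular, $H_N$ is $O(1)$-Ramsey. By \eqref{eq:H}, \eqref{eq:complement} and the trivial bound $0\le e(X)\le j^2$, the graph $H_n$ shows that \eqref{eq:count} is sharp for every $\ell$.

For Theorem~\ref{thm:main}, fix $\alpha>0$ and let $n^\alpha\le\ell<n$. Let $G$ be the disjoint union of $H=H_\ell$ and a graph on $n-\ell$ vertices in which every $j$-set spans $j^2/8+O(j^{3/2}\sqrt{\log n})$ edges. A typical random graph of density $1/4$ will do, and $G$ is then $O(1)$-Ramsey. By \eqref{eq:complement} and \eqref{eq:H}, an $\ell$-set $U$ with exactly $j$ vertices outside $H$ satisfies
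\begin{equation}\label{eq:example}
e(H)-e(U)=g(j)+O\big(j^{3/2}\sqrt{\log n}\big),\qquad\text{where }g(j)=j\ell/2-3j^2/8.
\end{equation}
Let $t=\lfloor c\ell^{2/3}/\log^{1/3}n\rfloor$ for a small constant $c>0$, and let $s=\min\{k,t\}$. For $j\le t$ the error in \eqref{eq:example} is at most $\ell/10$, and $g(j+1)-g(j)=(1/2-o(1))\ell$. For $t<j\le\ell$ we have $g(j)\ge j\ell/8$ and the error is $o(j\ell)$, so $e(H)-e(U)\ge t\ell/9$. Hence, for each integer $0\le i\le s/10$, no element of $\Psi(\ell,G)$ is within $\ell/10$ of
\[
x_i=e(H)-\tfrac12\big(g(i)+g(i+1)\big).
\]
Taking $j=0$ and $j=s$ in \eqref{eq:example} shows that for $i=\lfloor s/10\rfloor$, both $M_\ell-x_i$ and $x_i-m_\ell$ are $\Omega(s\ell)$. Since $D_\ell\le k\ell$, the conclusion of Theorem~\ref{thm:main} requires
\[
\eta=\Omega(s/k)=\Omega\Big(\min\Big\{1,\frac{\ell^{2/3}}{k\log^{1/3}\ell}\Big\}\Big).
\]
Moreover, the gaps make up a proportion $\Omega(s/k)$ of $[m_\ell,M_\ell]$. So the condition $n-\ell=\omega(n^{2/3}/\log^{1/3}n)$ is needed to guarantee $|\Psi(\ell,G)|\ge(1-o(1))D_\ell$.

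For Theorem~\ref{thm:EM}, take $G=H=H_n$ and put $\ell=n$. A set $U$ omitting exactly $j$ vertices satisfies \eqref{eq:example} with $g(j)=jn/2-j^2/4$. The same argument with $s=t$ gives a positive integer outside $\Phi(G)$ which is $\Omega(n^{5/3}/\log^{1/3}n)$ below $e(G)$.

\section{Concluding remarks}\label{sec:concluding}

We have shown that for a Ramsey graph, $\Psi(G)$ consists of all integer points between its lower and upper boundary, apart from a thin layer along the boundary. Our bound on the width of this layer is optimal in the worst case for $\ell\ge n^{\Omega(1)}$. We do not claim optimality for $\ell=n^{o(1)}$. Indeed, by~\cite{PR} no values at all are missing when $\ell$ is a small multiple of $\log n$. It would be interesting to know the smallest $\ell$ for which $\Psi(\ell,G)$ can fail to be an interval, and to find the true width of the layer in a random graph.

Our method produces a subgraph with given parameters, but it does not estimate how many there are. In particular, it does not recover the point probability estimates of~\cite{KSSS}. One could ask for conditions on a Ramsey graph under which the number of edges in a random $\ell$-set satisfies a local limit theorem, as it does in random graphs~\cite{BPST}.

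Finally, the proof of Lemma~\ref{lem:weighted} uses the Ramsey property only to ensure that sets of at least $N^\delta$ vertices, for a small absolute constant $\delta>0$, have density bounded away from $0$ and $1$. We made no attempt to optimise $\delta$. A version for some $\delta>1/2$ would apply to Paley graphs.

\end{document}
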